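# The extended Courant property always fails in dimension at least three, and holds for rectangles

Claude

*Autonomous unpublished manuscript*

**Abstract.** The extended Courant property asserts that a linear combination of the first $k$ Laplace eigenfunctions has at most $k$ nodal domains. It was known to fail for particular domains and metrics. We prove that it fails on every compact manifold and every bounded domain of dimension $n\ge3$, for all large $k$. The asymptotic excess is at least a factor $n!\,\zeta_n\ge n!/2^{n-1}$, where $\zeta_n$ is the asymptotic constant for the number of components of real algebraic hypersurfaces. For smooth nodal sets this factor is optimal. In dimension two we prove that the property holds for all rectangles, as Gladwell and Zhu conjectured. We also prove that it fails by arbitrarily large margins on generic closed surfaces and generic convex domains.

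## 1. Introduction

Throughout, $n\ge 2$ and $X$ is one of the following:

* the interior of a compact connected smooth Riemannian $n$-manifold, with the Dirichlet or Neumann condition if there is a boundary;
* a bounded domain in $\mathbb R^n$ with the Dirichlet condition;
* a bounded Lipschitz domain in $\mathbb R^n$ with the Neumann condition.

Let $\lambda_1<\lambda_2\le\cdots$ be the eigenvalues of $H=-\Delta$. Let $u_1>0,u_2,\dots$ be any corresponding real orthonormal basis of eigenfunctions, and put $E_k=\operatorname{span}(u_1,\dots,u_k)$. Weyl's law reads
$$k\sim c_n|X|\lambda_k^{n/2},\qquad c_n=\omega_n/(2\pi)^n, \tag{1}$$
where $\omega_n$ is the volume of the unit ball.

Let $\beta(f)$ be the number of components of $X\setminus f^{-1}(0)$, and set
$$\nu(k)=\sup\{\beta(f):0\ne f\in E_k\}.$$
Let $\nu^{\rm reg}(k)$ be the same supremum over those $f$ that have $0$ as a regular value in $X$. Then
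$$\nu^{\rm reg}(k)\le\nu(k)\le2\nu^{\rm reg}(k).$$
For the second inequality, apply Sard's theorem to $f/u_1$ and consider $f\mp tu_1$ with small $t>0$.

The *extended Courant property* (ECP), stated in a footnote of Courant and Hilbert [CH, p. 454], says that $\nu(k)\le k$ for all $k$.

### Previous results

The ECP holds in dimension one by a theorem of Sturm. It holds on the round $\mathbb{RP}^2$ (Arnold; Leydold [L]) and fails on the round $\mathbb{RP}^3$ (Viro [V]). According to [BCH], $\mathbb{RP}^2$ was the only compact example of dimension at least two in which it had been proved. Gladwell and Zhu [GZ] verified it for the first 13 Dirichlet eigenvalues of the square. They conjectured it for the square, for rectangles, and for convex planar domains.

Bérard and Helffer [BH1] disproved the ECP for:

* the $n$-cube and nearby boxes, when $n\ge3$ (Dirichlet) or $n\ge4$ (Neumann);
* the equilateral triangle;
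* some domains with cracks.

They also record that Arnold asserted its failure for a generic metric on the sphere, without a precise statement or a proof. Smooth convex counterexamples appear in [BH2].

Buhovsky, Logunov and Sodin [BLS] constructed a metric on $\mathbb T^2$ with $\nu(k)=\infty$ for large $k$. Bérard, Charron and Helffer [BCH] found such metrics arbitrarily near the flat torus and the round $2$-sphere; see also [K].

These results concern special geometries. On a general closed manifold, the lower bound known to me is $\nu(k)\ge c(X)k$, with an unspecified constant $c(X)>0$ [B+].

### New results

Let $b_n(d)$ be the largest number of components of the real locus of a nonsingular real hypersurface of degree $d$ in $\mathbb P^n$. Put
$$\zeta_n=\limsup_{d\to\infty}b_n(d)/d^n,\qquad \gamma_n=n!\,\zeta_n .$$
The following values and bounds are known.

* Harnack's theorem gives $\gamma_2=1$.
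* One has $3/8\le\zeta_3\le5/12$ (Brugallé [Br, §6], building on Bihan [Bi1, Bi2]). Hence $9/4\le\gamma_3\le5/2$.
* The polynomials $\sum_i q(x_i)^2-\varepsilon$, where $q$ has only simple real roots, give $\zeta_n\ge2^{-n}$. Hence $\gamma_n>1$ for $n\ge4$. Bihan [Bi2] improved this to $\zeta_n\ge2^{1-n}$.

**Theorem A.** *For every $X$ of dimension $n$,*
$$\liminf_{k\to\infty}\frac{\nu^{\rm reg}(k)}k\ \ge\ \gamma_n .$$
*In particular, if $n\ge3$, then $\nu(k)>k$ for all sufficiently large $k$.*

*The constant is optimal. On the round $\mathbb{RP}^n$, and on every box $\prod_i(0,L_i)$ with the Dirichlet or Neumann condition, $\nu^{\rm reg}(k)/k\to\gamma_n$.*

The restriction $n\ge3$ is necessary, even among boxes.

**Theorem B.** *Consider any rectangle, with the Dirichlet or Neumann condition on each side. Let $\lambda$ be an eigenvalue and put $\kappa(\lambda)=\min\{k:\lambda_k=\lambda\}$. Every nonzero linear combination of eigenfunctions with eigenvalues at most $\lambda$ has at most $\kappa(\lambda)$ nodal domains.*

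This proves the Gladwell–Zhu conjecture for squares and rectangles, in the strong form of the ECP used in [BH1]. With Theorem A and Sturm's theorem, it shows that **a box has the ECP if and only if its dimension is at most two**.

Rectangles are exceptional in dimension two.

**Theorem C.** *Let $\Phi:\mathbb N\to\mathbb N$ be any function. Then $\nu(k)>\Phi(k)$ for infinitely many $k$:*

1. *for a residual set of smooth metrics on any closed connected surface;*
2. *for a residual set of smooth bounded simply connected planar domains, with the Dirichlet or the Neumann condition.*

Here domains are parametrized by smooth embeddings of the closed disc. Both spaces carry the $C^\infty$ topology and are Baire spaces. Domains with positive boundary curvature form an open set, so the conclusion also holds for generic smooth strictly convex domains. Theorems A and C together prove Arnold's assertion on every closed manifold of dimension at least two.

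**Sources of the methods.** The link with Hilbert's sixteenth problem is Arnold's. The Chebyshev substitution on boxes is classical and is used in [BH1]. Lemma 3 is an elementary case of Viro's patchworking. Inserting local models at the scale of the wavelength is a familiar device; see for example [NS] and, in algebraic geometry, [A]. Here it is done with no asymptotic loss in the number of components. Creating many nodal domains by a small oscillation along a critical curve is the mechanism of [BLS, BCH].

## 2. Ovals

An *oval* of a smooth function $f$ is a compact component of $f^{-1}(0)$ on which $df$ does not vanish.

**Lemma 1.**

(a) *Any finite set of ovals persists under perturbations that are sufficiently $C^1$-small on a compact neighbourhood of those ovals.*

(b) *If $f$ has $m$ ovals, each contained in one of a family of disjoint coordinate balls, then $\beta(f)\ge m$.*

(c) *If $0$ is a regular value of $f$ on a connected manifold, then $\beta(f)\le1+b_0(f^{-1}(0))$, where $b_0$ counts components.*

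*Proof.* (a) An oval $S$ has a neighbourhood $S\times[-t,t]$ in which $f$ is the second coordinate. In that neighbourhood the zero set of a $C^1$-close function is a graph over $S$.

(b) By the Jordan–Brouwer theorem, each oval bounds a region in its ball. Assign to it the nodal domain adjacent to it from the inside. That domain lies inside the oval. If two ovals received the same domain, each would lie inside the other, which is impossible.

(c) Take the nodal domains as vertices and the components of $f^{-1}(0)$ as edges. This graph is connected. ∎

We also use Milnor's bound [M]: the zero set of a polynomial of degree $d$ in $\mathbb{RP}^{m}$, or in a closed $m$-dimensional cube, has $O_m(d^m)$ components.

## 3. Transplanting a periodic function

**Proposition 2.** *Let $\Pi=\prod_i(-L_i,L_i)$ and $R>0$. Let $F=\sum_\xi a_\xi e^{i\xi\cdot x}$ be a real trigonometric polynomial with period $2L_i$ in $x_i$ and with all frequencies satisfying $|\xi|\le R$. Suppose that $F$ has $m$ ovals in $\Pi$. Then, for every $X$ of dimension $n$,*
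$$\liminf_{k\to\infty}\frac{\nu^{\rm reg}(k)}k\ge\frac{m}{c_n|\Pi|R^n}.$$

*Proof.* Fix $\rho>1$. Apply Vitali's covering theorem to small normal coordinate balls. This gives finitely many disjoint coordinate balls $Q_j\Subset X$ on which
$$\rho^{-2}g_{\rm Eucl}\le g\le\rho^2g_{\rm Eucl},$$
together with concentric balls $Q_j'\Subset Q_j$ whose Euclidean volumes satisfy
$$\sum_j|Q_j'|\ge\rho^{-n-1}|X|.$$
Choose $\chi_j\in C_c^\infty(Q_j)$ equal to $1$ on $Q_j'$. Put
$$\Lambda=\rho^2R,\qquad h=\Lambda/\sqrt{\lambda_k},\qquad w_h=\sum_j\chi_j(x)F(x/h),$$
where each summand is written in its own chart.

Let $r_h$ be the spectral projection of $w_h$ onto the eigenvalues that are at least $\lambda_k$. Then
$$f_h=w_h-r_h\in E_k .$$
The function $r_h$ is smooth in $X$ and lies in the domain of every power of $H$.

*Step 1: the remainder is small on average.* For each fixed integer $p\ge0$, direct differentiation gives
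$$(h^2H)^p\big(\chi_je^{i\xi\cdot x/h}\big)=\big(|\xi|_g^{2p}\chi_j+O_p(h)\big)e^{i\xi\cdot x/h}.$$
Since $|\xi|_g\le\rho R$, it follows that
$$\|(h^2H)^pw_h\|_2\le C(\rho R)^{2p}+O_p(h),$$
with $C$ independent of $p$.

On the spectral subspace containing $r_h$ we have $h^2H\ge\Lambda^2$. So, for integers $p\ge s\ge0$,
$$\limsup_{h\to0}\|(h^2H)^sr_h\|_2\le\Lambda^{2s-2p}\limsup_{h\to0}\|(h^2H)^pw_h\|_2\le C\Lambda^{2s}\rho^{-2p}.$$
Letting $p\to\infty$, we obtain
$$\|(h^2H)^sr_h\|_2\longrightarrow0\qquad\text{for every fixed }s\ge0. \tag{2}$$

*Step 2: the remainder is small on almost every cell.* A *cell* is a set $h(v+\Pi)\subset Q_j'$ with $v\in\prod_i2L_i\mathbb Z$. The number of cells is
$$(1+o(1))\,\frac{\sum_j|Q_j'|}{h^n|\Pi|}.$$
Use the coordinate $y\in2\Pi$ given by $x=h(v+y)$. In this coordinate the operators $h^2H$ are uniformly elliptic, and each derivative of their coefficients is uniformly bounded.

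Fix $s$ with $2s>n/2+1$. Interior elliptic estimates and Sobolev embedding give
$$\|r_h(h(v+\cdot))\|_{C^1(\overline\Pi)}^2\le Ch^{-n}\int_{h(v+2\Pi)}\big(|r_h|^2+|(h^2H)^sr_h|^2\big).$$
The doubled cells have bounded overlap. By (2), the sum of the left-hand sides over all cells is $o(h^{-n})$.

Hence, for each fixed $\delta>0$, the rescaled $f_h$ is within $\delta$ of $F$ in $C^1(\overline\Pi)$ on all but $o(h^{-n})$ cells. Choose $\delta$ by Lemma 1(a). Then each of these good cells contains $m$ ovals of $f_h$.

*Step 3: counting.* Replace $f_h$ by $f_h-tu_1$, where $t$ is a regular value of $f_h/u_1$ small enough to preserve these ovals. The new function lies in $E_k$ and has $0$ as a regular value. By Lemma 1(b) and (1),
$$\nu^{\rm reg}(k)\ge(1-o(1))\frac{m\rho^{-n-1}|X|}{h^n|\Pi|}=(1-o(1))\,\rho^{-3n-1}\frac{m}{c_n|\Pi|R^n}\,k .$$
Now let $\rho\to1$. ∎

## 4. Proof of Theorem A

For a finite set $A\subset\mathbb Z^n$, let $z(A)$ be the supremum of the number of ovals in $\mathbb R^n$ of the real exponential sums $\sum_{a\in A}c_ae^{a\cdot t}$. Set $z(\emptyset)=0$.

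The substitution $x_i=e^{t_i}$ identifies these ovals with ovals of Laurent polynomials in $(0,\infty)^n$. The function $z$ is monotone in $A$ and invariant under affine automorphisms of $\mathbb Z^n$.

**Lemma 3.** *If a hyperplane strictly separates $A$ and $B$, then $z(A\cup B)\ge z(A)+z(B)$.*

*Proof.* Choose $v\neq0$ and $c$ with $v\cdot a<c<v\cdot b$ for all $a\in A$ and $b\in B$. Given exponential sums $f_A$ and $f_B$ supported on $A$ and $B$, put
$$F_s(t)=f_A(t)+e^{cs}f_B(t-sv).$$
This sum is supported on $A\cup B$. As $s\to+\infty$,
$$F_s\to f_A\qquad\text{and}\qquad e^{-cs}F_s(\cdot+sv)\to f_B$$
in $C^1$ on compact sets. By Lemma 1(a), $F_s$ has a copy of the ovals of $f_A$. It also has a copy of the ovals of $f_B$, translated by $sv$ and hence disjoint from the first copy. ∎

**Lemma 4.** *Let $A_R=\{a\in\mathbb Z_{\ge0}^n:|a|\le R\}$. Then*
$$\liminf_{R\to\infty}\frac{z(A_R)}{\omega_n(R/2)^n}\ge\gamma_n .$$

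*Proof.* Let $S_d=\{a\in\mathbb Z^n_{\ge0}:\sum_i a_i\le d\}$. By Milnor's bound, only $O(d^{n-1})$ components of a nonsingular hypersurface of degree $d$ meet the hyperplane at infinity. The others are ovals in $\mathbb R^n$, and a translation moves them into $(0,\infty)^n$. Thus
$$z(S_d)\ge b_n(d)-O(d^{n-1}). \tag{3}$$

Fix $d$ and put $D=d+n+1$. The hyperplanes $x_i\in D\mathbb Z$ and $x_i-x_j\in D\mathbb Z$ cut each cube of the grid $D\mathbb Z^n$ into $n!$ open simplices. Up to a lattice translation and a permutation of the coordinates, each simplex is
$$0<x_1<\dots<x_n<D.$$
The affine lattice automorphism
$$x\mapsto(x_1-1,\ x_2-x_1-1,\ \dots,\ x_n-x_{n-1}-1)$$
maps the lattice points of this simplex bijectively onto $S_d$.

The positive orthant of the ball of radius $R$ contains $(1+o(1))\,\omega_n(R/2)^n/D^n$ grid cubes. Discard the lattice points that lie on the hyperplanes, and apply Lemma 3 to one hyperplane at a time. This gives
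$$z(A_R)\ge(1-o(1))\,\omega_n(R/2)^n\,\frac{n!\,z(S_d)}{(d+n+1)^n}.$$
Let $R\to\infty$, and then take the upper limit as $d\to\infty$, using (3). ∎

**The lower bound.** Let $\varepsilon>0$. For large $R$, Lemma 4 gives a polynomial $p$ with exponents in $A_R$ that has at least $(\gamma_n-\varepsilon)\omega_n(R/2)^n$ ovals in $(0,\infty)^n$. After rescaling the variables, these ovals lie in $(0,1)^n$. Put
$$F(x)=p(\cos x_1,\dots,\cos x_n).$$
All frequencies of $F$ have length at most $R$. Each of the chosen ovals of $p$ lifts to $2^n$ ovals of $F$ in $\Pi=(-\pi,\pi)^n$. Since $c_n|\Pi|=\omega_n$, Proposition 2 gives
$$\liminf_{k\to\infty}\nu^{\rm reg}(k)/k\ge\gamma_n-\varepsilon .$$

**Projective space.** For even $d$, the homogeneous polynomials of degree $d$ restrict to the span of the first $\binom{d+n}{n}$ eigenfunctions of $\mathbb{RP}^n$. Given $k$, take the least even $d$ with $k\le\binom{d+n}n$. Then $k\sim d^n/n!$.

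A polynomial with regular real zero set can be made nonsingular over $\mathbb C$ by a small perturbation, which does not change the topology of that set. By Lemma 1(c),
$$\nu^{\rm reg}(k)\le b_n(d)+1\le(\gamma_n+o(1))k .$$
Hence $\nu^{\rm reg}(k)/k\to\gamma_n$ on $\mathbb{RP}^n$.

Now apply Proposition 2 with $X=\mathbb{RP}^n$. It shows that every $F$ as in that proposition satisfies
$$m\le\gamma_nc_n|\Pi|R^n. \tag{4}$$

**Boxes.** Let $X=\prod_i(0,L_i)$, let $k\ge2$, and let $f\in E_k$ have $0$ as a regular value. The Chebyshev identities give
$$f/u_1=p\big(\cos(\pi x_1/L_1),\dots,\cos(\pi x_n/L_n)\big),\qquad\deg p=O(\sqrt{\lambda_k}).$$
The right-hand side is a trigonometric polynomial with frequencies of length at most $\sqrt{\lambda_k}$. By reflection, each oval of $f$ gives $2^n$ ovals in $\Pi=\prod_i(-L_i,L_i)$, and $|\Pi|=2^n|X|$. By (4) and (1), $f$ has at most $(\gamma_n+o(1))k$ ovals.

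The set $p^{-1}(0)\cap(-1,1)^n$ has finitely many components. For $t<1$ close to $1$, every noncompact component meets the boundary of $[-t,t]^n$. Milnor's bound on the faces shows that there are $O(\lambda_k^{(n-1)/2})=o(k)$ such components. Lemma 1(c) now gives $\beta(f)\le(\gamma_n+o(1))k$, uniformly in $f$. This proves Theorem A. ∎

## 5. Proof of Theorem B

For a nonzero polynomial $p\in\mathbb R[x,y]$, let $P(p)$ be the convex hull of the points of $\mathbb Z_{\ge0}^2$ that are coordinatewise at most some exponent of $p$. This is the Newton polygon of a generic translate of $p$. Hence
$$P(pq)=P(p)+P(q).$$

Call an edge of such a polygon $P$ *oblique* if it is parallel to neither axis. The outer normal of an oblique edge has two positive coordinates. We write:

* $\#P$ for the number of lattice points of $P$;
* $e(P)$ for the number of oblique edges;
* $B(P)$ for the lattice perimeter, which for a segment means twice its lattice length.

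Under Minkowski sums, $B$ is additive and $e$ is subadditive.

**Proposition 5.** *Let $p=p_1\cdots p_r$, where the $p_i$ are pairwise nonproportional real polynomials that are irreducible over $\mathbb C$. Put $P=P(p)$. Then $(-1,1)^2\setminus p^{-1}(0)$ has at most $\#P-e(P)$ components.*

*Proof.* If $P$ is a point or a segment, then $p$ depends on at most one variable and the claim is clear. So assume that $P$ is two-dimensional. Let $I$ be its number of interior lattice points, so that $\#P=I+B(P)$.

*Step 1: the genus inequality.* Let $C_i$ be the compact Riemann surface normalizing $\{p_i=0\}$, with its real structure, and let $g_i$ be its genus. Let
$$\delta=\sum_q\big(\text{number of branches at }q-1\big),$$
where $q$ runs over the singular points of the complex affine curve $\{p=0\}$. We claim that
$$\sum_i g_i+\delta\le I+r-1. \tag{5}$$

After a generic translation, $P$ is the Newton polygon of $p$, no component is a coordinate axis, and all singular points lie in $(\mathbb C^*)^2$. Take a smooth complete toric surface whose fan refines the normal fan of $P$. In it, the closure of $\{p=0\}\cap(\mathbb C^*)^2$ is a reduced curve with $r$ components, and it belongs to the linear system of $P$. Every curve in this system has arithmetic genus $I$ [CLS, §10.5].

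The arithmetic genus also equals $\sum_i g_i+\sum_q\delta_q-r+1$. Each delta invariant $\delta_q$ is at least the number of branches at $q$ minus one. This proves (5).

*Step 2: Euler's formula.* Return to the original coordinates, and let $\beta$ be the number of components to be bounded. Choose a rectangle $K=[x_0,x_1]\times[y_0,y_1]\subset(-1,1)^2$ whose interior meets all of them. Choose it generically, so that its corners are off the curve and the four lines containing its sides meet the affine curve transversally at smooth points.

The part of $C_i(\mathbb R)$ lying over $K$ is a compact one-manifold. Say it consists of $\alpha_i$ arcs and $c_i$ circles. Attach all the arcs to $\partial K$ at their endpoints and add the circles. The resulting graph has first Betti number $1+\sum_i(\alpha_i+c_i)$.

Apart from isolated points, the plane graph $\partial K\cup(K\cap p^{-1}(0))$ is obtained from this graph by at most $\delta$ identifications of two points. Each identification raises the first Betti number by at most one. The first Betti number of a plane graph is its number of bounded faces. Using (5), we get
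$$\beta\le1+\sum_i(\alpha_i+c_i)+\delta\le I+\sum_i(\alpha_i+c_i+1-g_i).$$
Since $B$ is additive and $e$ is subadditive, it remains to prove, for each $i$,
$$\alpha_i+c_i+1-g_i\le B(P(p_i))-e(P(p_i)). \tag{6}$$

*Step 3: one component.* Drop the index $i$. If the component is a line parallel to an axis, then $\alpha\le1$, $c=g=0$, $B=2$ and $e=0$, so (6) holds.

Otherwise let $a,b\ge1$ be its degrees in $x$ and in $y$. Then $B=a+b+\ell$, where $\ell$ is the total lattice length of the edges not lying on the axes. Note that $\ell\ge e$.

The curve meets a horizontal line in at most $a$ points and a vertical line in at most $b$ points. Hence $\alpha\le a+b$. By the Harnack–Klein inequality, $C(\mathbb R)$ has at most $g+1$ components. There are two cases.

* If $\alpha=0$, the left side of (6) is at most $2\le a+b$.
* If $\alpha\ge1$, then $c\le g$, so the left side of (6) is at most $\alpha+1$.

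This proves (6) unless $\alpha=a+b$ and $\ell=e$. In that case we find a component of $C(\mathbb R)$ with no point over $K$. This gives $c\le g-1$, and hence (6).

The meromorphic functions $x$ and $y$ on $C$ have degrees $b$ and $a$. Since $\alpha=a+b$, every point of $C$ with $x\in\{x_0,x_1\}$ or $y\in\{y_0,y_1\}$ is an endpoint of an arc. Such a point lies over a side of $K$ and not over a corner. Consequently the set
$$W=\{x\notin[x_0,x_1]\ \text{and}\ y\notin[y_0,y_1]\}\subset C(\mathbb R),$$
in which the value $\infty$ is allowed, is both open and closed. It remains to show that $W$ is nonempty.

Since $\ell=e$ and $\ell\geq1$, there is an oblique edge of lattice length one. Write its endpoints as $(i,j+u)$ and $(i+v,j)$, with $u,v$ coprime positive integers. As $t\to+\infty$,
$$p(\xi t^u,\eta t^v)=t^{ui+vj+uv}\big(\xi^i\eta^j(c'\eta^u+c''\xi^v)+O(1/t)\big),\qquad c'c''\ne0 .$$
One of $u,v$ is odd; by symmetry, say $v$. Put $\eta=1$. Then $c'+c''\xi^v$ changes sign at a nonzero real $\xi$. So the curve has real points with both $|x|$ and $|y|$ arbitrarily large. All but finitely many of these are smooth points, and they lift to $C(\mathbb R)$. Thus $W\ne\emptyset$. ∎

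*Proof of Theorem B.* On an interval $(0,L)$ the eigenvalues are $(\pi/L)^2(i+s)^2$ for $i\ge0$, where $2s\in\{0,1,2\}$ is the number of Dirichlet endpoints. The $i$-th eigenfunction is the ground state times a polynomial of degree $i$ in $\cos(\pi x/L)$.

The eigenvalues of the rectangle are therefore the values on $\mathbb Z_{\ge0}^2$ of
$$\mu(i,j)=(\pi/L_1)^2(i+s_1)^2+(\pi/L_2)^2(j+s_2)^2 .$$
This function is strictly convex, and on $[0,\infty)^2$ it increases in each variable. So a combination $f$ as in the theorem has the form
$$f=u_1\,p\big(\cos(\pi x/L_1),\cos(\pi y/L_2)\big),\qquad P(p)\subset\{\mu\le\lambda\}.$$

Remove repeated factors from $p$. Also remove every real irreducible factor that splits over $\mathbb C$; such a factor has only finitely many real zeros. These operations do not change the number of nodal domains, and they can only shrink $P=P(p)$. Proposition 5 then gives
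$$\beta(f)\le\#P-e(P).$$

Suppose that $v\in P$ satisfies $\mu(v)=\lambda$. By strict convexity, $v$ is the unique maximizer on $P$ of the linear form $\nabla\mu(v)$, whose coefficients are nonnegative. After a small perturbation of this form, $v$ is the unique maximizer of a form with positive coefficients.

The normals of the oblique edges divide the open positive quadrant into $e(P)+1$ sectors. So there are at most $e(P)+1$ such points $v$. Therefore
$$\kappa(\lambda)=1+\#\{v\in\mathbb Z_{\ge0}^2:\mu(v)<\lambda\}\ge1+\#P-(e(P)+1)\ge\beta(f).\qquad∎$$

## 6. Proof of Theorem C

By pulling back, we regard all the geometries as metrics on a fixed compact surface $\Sigma$, which is either closed or the closed disc.

Let $\mathcal U_l$ be the set of metrics, or of embeddings, with the following property: for some $k\ge l$ with $\lambda_k<\lambda_{k+1}$, there is an $f\in E_k$ such that $\{f<0\}$ has more than $\Phi(k)$ components. It suffices to show that each $\mathcal U_l$ is open and dense.

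### 6.1. Openness

Take such $k$ and $f$. Choose points $x_1,\dots,x_{\Phi(k)+1}$ in distinct components of $\{f<0\}$. Choose $t>0$ such that $f/u_1<-2t$ at all these points.

For a nearby metric the spectral gap persists. By continuity of spectral projections and elliptic regularity, the new space $E_k$ contains a function $f'$ that is $C^1$-close to $f$, and the new ground state $u_1'$ is $C^1$-close to $u_1$. Hence $|f'/u_1'-f/u_1|<t$ everywhere. In the Dirichlet case this uses Hopf's lemma.

The set $\{f'+tu_1'<0\}$ is then contained in $\{f<0\}$ and contains every $x_i$. So it has more than $\Phi(k)$ components.

### 6.2. Two tools for density

**Lemma 6.** *Let $F\in C^\infty(\Sigma)$ lie in the domain of every power of $H$. For each point of $\Sigma$ and each $m$, some finite combination of eigenfunctions has the same $m$-jet as $F$ at that point.*

*Proof.* By elliptic regularity, the eigenfunction expansion of $F$ converges in $C^\infty(\Sigma)$. The $m$-jets of finite combinations form a linear subspace of a finite-dimensional space, and such a subspace is closed. ∎

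In dimension two, the Laplacian of $\sigma g$ is $\sigma^{-1}\Delta_g$. Both boundary conditions are unchanged by the conformal factor $\sigma$.

**Lemma 7.** *Let $\sigma_N,\sigma$ be positive smooth functions on $\Sigma$, with $\sigma_N\to\sigma$ uniformly. Let $\lambda_j$ be the eigenvalues of $-\sigma^{-1}\Delta$, and assume $\lambda_k<\lambda_{k+1}$. Let $E_k^N$ be the span of the first $k$ eigenfunctions of $H_N=-\sigma_N^{-1}\Delta$. Fix $1<p<\infty$.*

*For all large $N$, every $j\le k$, and every real $v\in W^{2,p}$ satisfying the boundary condition, there is a $\tilde v\in E_k^N$ with*
$$\|\tilde v-v\|_{W^{2,p}}\le C\,\|(\Delta+\lambda_j\sigma_N)v\|_{L^p}.$$
*The constant $C$ is independent of $N$ and $v$.*

*Proof.* Take a circle $\Gamma$ in the resolvent set of $-\sigma^{-1}\Delta$ that encloses exactly $\lambda_1,\dots,\lambda_k$. The operators $H_N$ converge in norm as maps from their common $W^{2,p}$ domain to $L^p$. Hence the resolvents $(w-H_N)^{-1}:L^p\to W^{2,p}$ are uniformly bounded for $w\in\Gamma$ and large $N$.

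By the min–max principle, the Riesz projection $\mathcal P_N$ associated with $\Gamma$ has range $E_k^N$. Finally,
$$\mathcal P_Nv-v=\frac1{2\pi i}\oint_\Gamma\frac{(w-H_N)^{-1}(H_N-\lambda_j)v}{w-\lambda_j}\,dw .$$
Take $\tilde v=\mathcal P_Nv$. ∎

Fix a metric or an embedding, and an integer $s\ge5$. We will first choose $k\ge l$ with $\lambda_k<\lambda_{k+1}$. Then, with $J=\Phi(k)+1$, we will construct smooth perturbations indexed by $N$ with two properties:

* they converge to the given geometry in $C^{s-1}$;
* for large $N$, the space $E_k^N$ contains a function with at least $J$ negative nodal domains.

The gap at $k$ persists for large $N$, and $s$ is arbitrary, so this proves density. In what follows, implied constants may depend on everything except $N$.

### 6.3. Closed surfaces

Take normal coordinates $z=(x,y)$ at some point. By Lemma 6 there is a combination $f=\sum_{j\le k}c_ju_j$ with
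$$f=y^2+O(|z|^{s+3}).$$
In particular, $\Delta f(0)=2$. Enlarge $k$ so that $k\ge l$ and $\lambda_k<\lambda_{k+1}$.

Choose $w\in C_c^\infty(\mathbb R^2)$ equal to $-\cos\pi x$ on $[0,2J]\times[-1,1]$. Put
$$W_N(z)=N^{-s-2}w(Nz),\qquad\sigma_N=1-\Delta W_N,\qquad v_j=u_j(1+\lambda_jW_N).$$
Then $\sigma_N\to1$ in $C^{s-1}$, and
$$(\Delta+\lambda_j\sigma_N)v_j=2\lambda_j\nabla u_j\cdot\nabla W_N-\lambda_j^2u_jW_N\Delta W_N .$$
The right side is $O(N^{-s-1})$ and is supported in a set of area $O(N^{-2})$. Its $L^{3/2}$ norm is therefore $O(N^{-s-7/3})$.

Since $W^{2,3/2}\subset C^0$, Lemma 7 gives $f_N\in E_k^N$ such that, uniformly,
$$f_N=\sum_j c_jv_j+o(N^{-s-2})=f-W_N\Delta f+o(N^{-s-2}).$$
On the rectangle $[0,2J/N]\times[-1/N,1/N]$ this becomes
$$f_N=y^2+2N^{-s-2}\big(\cos\pi Nx+o(1)\big).$$
For large $N$ and $0\le i<J$, the function $f_N$ is positive on the boundary of the square $[2i/N,(2i+2)/N]\times[-1/N,1/N]$ and negative at its centre. So it has at least $J$ negative nodal domains.

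### 6.4. Planar domains

Let $\Psi$ be a Riemann map from the unit disc $\mathbb D$ onto the domain. By the Kellogg–Warschawski theorem, it extends to a smooth diffeomorphism of the closures. We work on $\mathbb D$ with $H=-\sigma^{-1}\Delta$, where $\sigma=|\Psi'|^2$ and $\Delta$ is Euclidean.

Write $z=re^{i\theta}$ and $y=1-r$. Put $\tau=0$ in the Neumann case and $\tau=1$ in the Dirichlet case. For a function $a$, assumed to vanish on the boundary if $\tau=1$, define its trace by
$$Ta=(a/y^\tau)\big|_{y=0}.$$

Let $G$ be the Green operator of $-\Delta$ on $\mathbb D$. In the Neumann case, $G\psi$ is the mean-zero solution of $-\Delta V=\psi-\operatorname{mean}(\psi)$. The operator $G$ is symmetric. It is bounded from $L^p$ to $W^{2,p}$ for $1<p<\infty$, and from $C^1$ to $C^2$.

**Lemma 8.** *Let $a\in C^\infty(\overline{\mathbb D})$, vanishing on the boundary if $\tau=1$. Then the mean of $az^N$ is $O(N^{-\infty})$, and*
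$$\|G(az^N)\|_{L^4}=O(N^{-9/4}),\qquad\|G(az^N)\|_{C^2}=O(N),$$
$$TG(az^N)=2^{-\tau-1}N^{-2}e^{iN\theta}\,Ta+O(N^{-3}).$$

*Proof.* The estimate on the mean follows by integrating by parts in $\theta$. The $C^2$ bound follows from $\|az^N\|_{C^1}=O(N)$.

For the $L^4$ bound, use the symmetry of $G$ and integrate by parts twice in $\theta$:
$$\Big|\int G(az^N)\psi\Big|=N^{-2}\Big|\int z^N\partial_\theta^2(aG\psi)\Big|\le CN^{-2}\|z^N\|_{L^4}\|\psi\|_{L^{4/3}}.$$
Since $\|z^N\|_{L^4}=O(N^{-1/4})$, the bound follows by duality.

For the trace, write $a=\sum_m a_m(r)e^{im\theta}$. The modes with $|m|>N/2$ contribute $O(N^{-\infty})$. For $j\ge1$, Green's formula with the harmonic function $r^je^{-ij\theta}$ gives
$$TG\big(b(r)e^{ij\theta}\big)=j^{\tau-1}e^{ij\theta}\int_0^1b(r)r^{j+1}\,dr .$$
Apply this with $j=N+m$ and $b=a_mr^N$, for $|m|\le N/2$. We have
$$a_m=(Ta)_m\,y^\tau+O\big((1+|m|)^{-4}y^{\tau+1}\big)$$
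and
$$(N+m)^{\tau-1}\int_0^1(1-r)^\tau r^{2N+m+1}\,dr=2^{-\tau-1}N^{-2}+O\big((1+|m|)N^{-3}\big).$$
The remainder in $a_m$ contributes $O((1+|m|)^{-4}N^{-3})$. Summing over $m$ proves the trace formula. ∎

*The unperturbed combination.* We first construct $F\in C^\infty(\overline{\mathbb D})$ in the domain of every power of $H$, with
$$F=y^{\tau+2}+O(y^{\tau+3}).$$
Write its Taylor series at the boundary as $\sum_iF_i(\theta)y^i$. The boundary condition for $H^jF$ says that the coefficient of $y^{1-\tau}$ in $H^jF$ vanishes. This coefficient is a nowhere vanishing multiple of $F_{2j+1-\tau}$, plus terms linear in the earlier $F_i$ and their derivatives.

So the $F_i$ with $i\equiv\tau\pmod2$ can be chosen freely, and the others are then determined recursively. Take $F_{\tau+2}=1$ and all other free coefficients zero. Borel's lemma gives $F$.

By Lemma 6, some $f=\sum_{j\le k}c_ju_j$ has the same $(s+3)$-jet as $F$ at $z=1$. Enlarge $k$ so that $k\ge l$ and $\lambda_k<\lambda_{k+1}$. Near $z=1$,
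$$f/y^\tau=y^2(1+O(y))+O\big((|\theta|+y)^{s+3}\big). \tag{7}$$
Put $q=-\Delta f=\sum_j c_j\lambda_j\sigma u_j$. At $\theta=0$ we have $Tq=-(\tau+2)(\tau+1)<0$.

*The perturbation.* Put $\varepsilon=N^{-s}$, and define $\Psi_N$ by
$$\Psi_N(0)=\Psi(0),\qquad\Psi_N'=\Psi'\exp(\varepsilon z^N/2).$$
Then $\Psi_N\to\Psi$ in $C^s(\overline{\mathbb D})$, so $\Psi_N$ is an embedding for large $N$. If $\iota$ is the given embedding of the disc, its perturbation is $\Psi_N\circ\Psi^{-1}\circ\iota$. The new conformal factor is
$$\sigma_N=\sigma\big(1+\varepsilon\operatorname{Re}z^N+O(\varepsilon^2)\big).$$

Set
$$v_j=u_j+\varepsilon\lambda_j\operatorname{Re}G(\sigma u_jz^N).$$
In $(\Delta+\lambda_j\sigma_N)v_j$ the two terms $\pm\varepsilon\lambda_j\sigma u_j\operatorname{Re}z^N$ cancel. What remains is
$$(\Delta+\lambda_j\sigma_N)v_j=\varepsilon\lambda_j^2\sigma_N\operatorname{Re}G(\sigma u_jz^N)+O(\varepsilon^2)+O(\varepsilon N^{-\infty}).$$
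By Lemma 8 this is $O(\varepsilon N^{-9/4})$ in $L^4$. Since $W^{2,4}\subset C^1$, Lemma 7 gives $f_N\in E_k^N$ with
$$f_N=f+\varepsilon\operatorname{Re}G(qz^N)+R_N,\qquad\|R_N\|_{C^1}=o(\varepsilon N^{-2}).$$
In the Dirichlet case $R_N$ vanishes on the boundary. So $R_N/y^\tau=o(\varepsilon N^{-2})$ in both cases.

*Counting.* Consider the region $0\le N\theta\le(2J+1)\pi$, $0<y\le1/N$. There, (7) and the trace and $C^2$ estimates of Lemma 8 give
$$f_N/y^\tau=y^2(1+o(1))-c\,\varepsilon N^{-2}\big(\cos N\theta+o(1)\big)+O(\varepsilon Ny)$$
for a constant $c>0$. The last term is at most $y^2/2+O(\varepsilon^2N^2)$ in absolute value. Moreover $\varepsilon^2N^2=o(\varepsilon N^{-2})$, because $s\ge5$.

It follows that, for large $N$:

* $f_N>0$ on the arc $y=1/N$;
* $f_N>0$ on the radial segments $N\theta=\pi,3\pi,\dots,(2J+1)\pi$;
* $f_N<0$ at interior points close to the boundary points $\theta=2\pi i/N$, for $1\le i\le J$.

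The arc and the segments separate these $J$ points from one another. So $f_N$ has at least $J$ negative nodal domains. This proves density and completes the proof of Theorem C. ∎

## References

[A] M. Ancona, *Existence of real algebraic hypersurfaces with many prescribed components*, arXiv:2205.06617.

[BCH] P. Bérard, P. Charron, B. Helffer, *Non-boundedness of the number of super level domains of eigenfunctions*, J. Anal. Math. 146 (2022), 127–164.

[BH1] P. Bérard, B. Helffer, *On Courant's nodal domain property for linear combinations of eigenfunctions, Part I*, Doc. Math. 23 (2018), 1561–1585.

[BH2] P. Bérard, B. Helffer, *Level sets of certain Neumann eigenfunctions under deformation of Lipschitz domains. Application to the Extended Courant Property*, arXiv:1805.01335.

[Bi1] F. Bihan, *Asymptotic behaviour of Betti numbers of real algebraic surfaces*, Comment. Math. Helv. 78 (2003), 227–244.

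[Bi2] F. Bihan, *Asymptotiques de nombres de Betti d'hypersurfaces projectives réelles*, arXiv:math/0312259.

[Br] E. Brugallé, *Real plane algebraic curves with asymptotically maximal number of even ovals*, Duke Math. J. 131 (2006), 575–587; arXiv:math/0411097.

[BLS] L. Buhovsky, A. Logunov, M. Sodin, *Eigenfunctions with infinitely many isolated critical points*, Int. Math. Res. Not. 2020, no. 24, 10100–10113.

[B+] L. Buhovsky, J. Payette, I. Polterovich, L. Polterovich, E. Shelukhin, V. Stojisavljević, *Coarse nodal count and topological persistence*, arXiv:2206.06347.

[CH] R. Courant, D. Hilbert, *Methods of Mathematical Physics*, Vol. I, Interscience, 1953.

[CLS] D. Cox, J. Little, H. Schenck, *Toric Varieties*, Amer. Math. Soc., 2011.

[GZ] G. Gladwell, H. Zhu, *The Courant–Herrmann conjecture*, Z. Angew. Math. Mech. 83 (2003), 275–281.

[K] R. Koirala, *Nested nodal loops for sums of Laplace eigenfunctions*, arXiv:2605.18705.

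[L] J. Leydold, *On the number of nodal domains of spherical harmonics*, Topology 35 (1996), 301–321.

[M] J. Milnor, *On the Betti numbers of real varieties*, Proc. Amer. Math. Soc. 15 (1964), 275–280.

[NS] F. Nazarov, M. Sodin, *On the number of nodal domains of random spherical harmonics*, Amer. J. Math. 131 (2009), 1337–1357.

[V] O. Viro, *Construction of multicomponent real algebraic surfaces*, Soviet Math. Dokl. 20 (1979), 991–995.
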